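\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\XX{\mathbb{X}}
\def\Q{\mathcal{Q}}
\def\K{\mathcal{K}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\U{\mathcal{U}}
\def\PP{\mathcal{P}}
\def\re{\operatorname{Re}}

\begin{document}
\sloppy

\title[Negative sectional curvature on convex domains]{On K\"ahler metrics of negative sectional curvature on convex domains and Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth bounded convex domain of finite type in $\C^n$ carries a complete K\"ahler metric whose Riemannian sectional curvature lies between two negative constants. Hence a smooth bounded convex domain is Gromov hyperbolic for the Kobayashi distance exactly when it carries such a metric.

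We also determine the simply connected complex manifolds that carry a complete K\"ahler metric of negative sectional curvature. They are those having a strictly plurisubharmonic Morse exhaustion with a single critical point.
\end{abstract}

\maketitle

\section{Introduction and Main Result}

Gromov hyperbolicity is a coarse substitute for negative sectional curvature. For any class of hyperbolic spaces one may ask whether the coarse property comes from a true curvature bound. For a domain in $\C^n$ with its Kobayashi distance, the natural thing to look for is a complete K\"ahler metric with {\it pinched negative sectional curvature}: the curvatures of all real two-planes should lie between two negative constants.

The coarse theory began with Z.~Balogh and M.~Bonk \cite{BB}, who treated strongly pseudoconvex domains. H.~Gaussier and H.~Seshadri \cite{GS} showed that an analytic disc in the boundary of a smooth bounded convex domain destroys Gromov hyperbolicity. They also obtained the first weakly pseudoconvex hyperbolic examples, the ellipsoids $\{|z'|^2+|z_n|^{2p}<1\}$, from the theorem of J.~Bland \cite{Bl} that their K\"ahler--Einstein metrics have pinched negative sectional curvature. They asked whether finite type characterizes hyperbolicity among smooth bounded convex domains, and A.~Zimmer \cite{Zi} proved that it does, by an argument in which curvature plays no role. Without convexity, finite type suffices for pseudoconvex domains in $\C^2$ (M.~Fiacchi \cite{Fi}) but not in $\C^3$ (A.~Edigarian \cite{Ed}).

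On the side of curvature, the obstructions are well understood. P.~Yang \cite{Ya} proved that the polydisc has no complete K\"ahler metric with pinched negative bisectional curvature. F.~Bracci, H.~Gaussier and A.~Zimmer \cite{BGZ} proved that a smooth convex domain with a complete K\"ahler metric satisfying this condition near the boundary is of finite type. They conjectured that the two properties are equivalent for smooth bounded pseudoconvex domains.

Much less is known about existence. On a strongly pseudoconvex domain the classical metrics are negatively curved near the boundary (P.~Klembeck \cite{Kl}, S.Y.~Cheng and S.T.~Yau \cite{CY}). For the bisectional curvature this can be propagated to the whole domain (O.~Bakkacha \cite{Ba}), and S.~Gontard \cite{Go} has nontangential estimates at certain weakly pseudoconvex points. Negative bisectional curvature survives sums of metrics and restriction to complex submanifolds. Negative sectional curvature survives neither, and the known examples are special, such as those of Bland, those of C.K.~Cheung and H.~Wu \cite{CW}, and certain disc bundles \cite{HCW}. To our knowledge, existence was open even for strongly convex domains.

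Throughout the paper $n\ge2$, and $d^K_D$ is the Kobayashi distance of $D$. Our main result is the following.

\begin{theorem}\label{main}
Let $D$ be a bounded convex domain in $\C^n$ with $C^\infty$ boundary. The following are equivalent:
\begin{enumerate}
\item[(i)] $(D,d^K_D)$ is Gromov hyperbolic;
\item[(ii)] $\partial D$ is of finite type in the sense of D'Angelo;
\item[(iii)] $D$ carries a complete K\"ahler metric with pinched negative sectional curvature.
\end{enumerate}
\end{theorem}

The new implication is (ii)$\Rightarrow$(iii). It shows that the mechanism used in \cite{GS} for ellipsoids accounts for every smooth convex example. It proves the convex case of the conjecture of \cite{BGZ} in a stronger form, for the Riemannian curvature and on the whole domain. It also gives a new proof of Zimmer's implication (ii)$\Rightarrow$(i), with the sharper conclusion that $d_D^K$ is bi-Lipschitz to a CAT$(-1)$ K\"ahler distance. The curvature operator of our metric is in fact uniformly negative on real $(1,1)$-forms.

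The method is not tied to convexity. Call a smooth strictly plurisubharmonic exhaustion {\it elementary} if its only critical point is a nondegenerate minimum. Our second result identifies the complex structures of negatively curved K\"ahler Cartan--Hadamard manifolds.

\begin{theorem}\label{second}
For a connected complex manifold $X$ of dimension $n$ the following are equivalent:
\begin{enumerate}
\item[(i)] $X$ has an elementary exhaustion;
\item[(ii)] $X$ is simply connected and has a complete K\"ahler metric of strictly negative sectional curvature;
\item[(iii)] $X$ is simply connected and has a complete K\"ahler metric of nonpositive sectional curvature.
\end{enumerate}
Moreover, every nonempty sublevel set $\{\rho<c\}$ of an elementary exhaustion $\rho$ has a complete K\"ahler metric with pinched negative sectional curvature.
\end{theorem}

Thus every convex domain, including the polydisc and the other bounded symmetric domains, has a complete K\"ahler metric of strictly negative sectional curvature. For $\C^n$ this was observed by H.~Seshadri \cite{Se}. So it is the pinching, and not the sign, that detects finite type. Our proof of Theorem~\ref{main} uses smoothness in an essential way, and it leaves a question open:

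\smallskip
{\it Does every Gromov hyperbolic convex domain, with no boundary regularity, carry a complete K\"ahler metric with pinched negative sectional curvature?}
\smallskip

Here is an outline of the proofs. We use potentials $F\circ\rho$, an ansatz familiar from the work of E.~Calabi \cite{Ca}. If $F''/F'$ is large and grows at a suitable rate, then $F\circ\rho$ is negatively curved as soon as the level sets of $\rho$ are strongly pseudoconvex. In this range the level sets can be deformed freely. We single out a class of ``good'' potentials, from which one can enter and leave this range while keeping the curvature negative. This yields a gluing principle, and Theorem~\ref{second}.

For Theorem~\ref{main} we construct good potentials simultaneously on all convex polynomial models $\{\re w>P(z)\}$, by induction on their multitype at infinity. Far from its most degenerate region, a model resembles models of lower multitype, where a potential is already available. Inside that region we use an explicit potential, and we glue the two. Finally we transfer the result to $D$. The rescaling tools come from S.~Pinchuk \cite{Pi}, S.~Frankel \cite{Fr}, J.~McNeal \cite{Mc} and H.~Gaussier \cite{Ga}, and the multitype at infinity comes from \cite{Zi}.

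\section{Notations and Definitions}

$\bullet$ The {\it jet} $j\varphi$ of a smooth real function at a point, in a holomorphic chart, is the list of its partial derivatives of orders $1$ to $4$ there. The letters $c,C$ denote positive constants that may change from line to line.

\smallskip
$\bullet$ Suppose that $h=(\varphi_{i\bar j})$ is positive definite. Norms are taken with respect to $h$. We put $\ell=\partial\varphi$, $L=\|\ell\|^2$, $\ell^2=\ell\otimes\ell$, $|\ell|^2=\ell\otimes\bar\ell$, and
$$
B_{ik}=\varphi_{ik}-h^{p\bar q}\varphi_{ik\bar q}\,\varphi_p,\qquad \theta=\|B|_{\ker\ell}\|.
$$

$\bullet$ For a Hermitian tensor $A=(A^{i\bar j})$ we put
$$
\Q(A)=\big(\varphi_{i\bar jk\bar l}-h^{p\bar q}\varphi_{ik\bar q}\varphi_{p\bar j\bar l}\big)A^{i\bar j}A^{k\bar l},
$$
$$
\tau=h_{i\bar j}A^{i\bar j},\qquad v^i=A^{i\bar j}\bar\ell_j,\qquad a=\ell(v),\qquad b=\re B(v,v),
$$
and $|A|$ is the Hilbert--Schmidt norm. Let $X,Y$ be the $(1,0)$ parts of two real orthonormal vectors. Up to a universal positive factor, the sectional curvature of their plane is $-\Q(A)$ with $A=i(X\otimes\bar Y-Y\otimes\bar X)$, and $|A|$ lies between two universal positive constants. So $c|A|^2\le\Q\le C|A|^2$ implies pinched negative sectional curvature.

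\smallskip
$\bullet$ A complex symmetric form $Z$ is diagonal in some unitary basis, with entries $d_1\ge d_2\ge\dots\ge0$. Then $\|Z\|=d_1$ and $\|\wedge^2Z\|=d_1d_2$. The quantity $\beta_Z=Z_{ik}\bar Z_{jl}A^{i\bar j}A^{k\bar l}$ equals $\sum d_id_j\re\big((A^{i\bar j})^2\big)$, so
\begin{equation}\label{beta}
-\|\wedge^2Z\|\,|A|^2\le\beta_Z\le\|Z\|^2|A|^2 .
\end{equation}

\begin{definition}
(i) A jet is {\it Levi positive} if $\ell\ne0$ and $(\varphi_{i\bar j})$ is positive definite on $\ker\ell$.

(ii) A jet is {\it good} if $h>0$, $\ell\neq0$, $\Q$ is positive definite, $\|\wedge^2B\|<1$ and $\theta<1$.

(iii) A function is {\it uniformly good} on a set if its jets at the points of the set, each taken in a suitable chart, lie in one compact set of good jets.
\end{definition}

Conditions (i) and (ii) are open. They do not depend on the chart and are preserved when $\varphi$ is multiplied by a positive constant. Where $\varphi$ is uniformly good, $L$ is bounded and $h$ has pinched negative sectional curvature.

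\section{Proof of Theorem~\ref{main}}

The theorem follows from two propositions, proved in Sections~\ref{transfer} and~\ref{composite} respectively.

\begin{proposition}\label{boundary}
Let $D\ni0$ be a bounded convex domain with $C^\infty$ boundary of finite type. There is $\Phi\in C^\infty(D)$ that tends to $+\infty$ at $\partial D$ and, outside a compact set, is uniformly good with positive radial derivative.
\end{proposition}

\begin{proposition}\label{filling}
If a complex manifold has an elementary exhaustion that is uniformly good outside a compact set, then it has a complete K\"ahler metric with pinched negative sectional curvature.
\end{proposition}

Assume (ii). For $C$ large, a regularized maximum of $|z|^2$ and $\Phi-C$ is strictly plurisubharmonic and has positive radial derivative off the origin. It equals $|z|^2$ near $0$ and $\Phi-C$ near $\partial D$. Proposition~\ref{filling} gives (iii).

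The implication (iii)$\Rightarrow$(i) is the argument of \cite[Section 7]{GS}. By the Schwarz lemma \cite{Yau}, the K\"ahler metric is bounded above by a multiple of the Kobayashi metric and below by a multiple of the Carath\'eodory metric. These two coincide on convex domains \cite{Le}. So $d^K_D$ is bi-Lipschitz to the distance of a simply connected complete manifold of pinched negative curvature, and is Gromov hyperbolic. Finally (i)$\Rightarrow$(ii) is part of \cite[Theorem 1.1]{Zi}. \qed

\section{The curvature of composite potentials}\label{composite}

\subsection{The basic formula}

\begin{lemma}\label{formula}
Let $\varphi$ be strictly plurisubharmonic, let $F'>0$ and $\sigma=F''/F'\ge0$, and put $G=1+\sigma L$. The tensors of $F\circ\varphi$ are $\tilde h=F'(h+\sigma|\ell|^2)$,
\begin{equation}\label{Bformula}
\tilde B=\frac{F'}{G}\big(B-(\sigma+\sigma'L)\ell^2\big),
\end{equation}
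and $\tilde\Q=F'(\Q_\sigma+\mathcal R)$, where
\begin{align*}
\Q_\sigma&=\Q+\sigma\big(\tau^2+|A|^2+\beta_{B-\sigma\ell^2}/G\big),\\
\mathcal R&=2\sigma'\big(a\tau+|v|^2+b/G\big)+\Big(\sigma''+\sigma'\,\frac{\sigma^2L-\sigma-\sigma'L}{G}\Big)a^2 .
\end{align*}
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{formula}.} Take coordinates with $h=I$ and $\varphi_{ik\bar q}=0$ at the point, and normalize $F'=1$ there. Then $F'''=\sigma^2+\sigma'$ and $F''''=\sigma^3+3\sigma\sigma'+\sigma''$. With $Z=F'''\ell^2+\sigma B$ we have
$$
(F\circ\varphi)_{ik\bar q}=Z_{ik}\bar\ell_q+\sigma(\delta_{iq}\ell_k+\delta_{kq}\ell_i),\qquad
\tilde h^{p\bar q}=\delta_{pq}-\sigma\bar\ell_p\ell_q/G .
$$
Hence $\tilde B=B+\sigma\ell^2-(LZ+2\sigma\ell^2)/G$, which is \eqref{Bformula}. The fourth derivatives contribute
$$
\Q+\sigma(\tau^2+|A|^2+\beta_B)+2F'''(b+a\tau+|v|^2)+F''''a^2
$$
to $\tilde\Q$. The term to be subtracted is
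$$
\frac{L\beta_Z+4\sigma(F'''a^2+\sigma b)-4\sigma^3a^2}{G}+2\sigma^2(a\tau+|v|^2).
$$
Now collect terms, using $\beta_{xB+y\ell^2}=x^2\beta_B+2xyb+y^2a^2$ for real $x,y$. \qed

\medskip
One special case is classical \cite{CY}. Let $r<0$ be strictly plurisubharmonic, with tensors $h_r,L_r,B_r,\Q_r$. Put $R=-r$ and $E=R+L_r$. For $F(x)=-\log(-x)$ we have $\sigma=1/R$, $\sigma'=\sigma^2$ and $\sigma''=2\sigma^3$. So the tensors of $\varphi=-\log R$ satisfy
\begin{equation}\label{log}
h-|\ell|^2=\frac{h_r}{R},\qquad B+\ell^2=\frac{B_r}{E},\qquad
\Q=\tau^2+|A|^2+\frac1R\Big(\Q_r+\frac{\beta_{B_r}}{E}\Big).
\end{equation}

In particular $\rho_{\mathbb B}=-\log(1-|z|^2)$ has $\Q=\tau^2+|A|^2$ and $B=-\ell^2$. Up to a constant, automorphisms of the ball transform it into the functions $\rho_{\mathbb B}+\log|1+\langle z,\xi\rangle|^2$ with $|\xi|<1$. These have good jets at $0$ for $0<|\xi|\le1$. Therefore $\rho_{\mathbb B}$ is uniformly good on $\{\rho_{\mathbb B}\ge1\}$. For $|\xi|=1$ we obtain, after a Cayley transform, the {\it Siegel potential} $-\log(\re w-|z|^2)$. It satisfies the same two identities, with $L=1$.

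\subsection{Two ranges of negative curvature}

It is convenient to describe $F$ by the function $\omega=1/(1+\sigma)\in(0,1]$. Then
\begin{equation}\label{omega}
\sigma'=-\omega'/\omega^2,\qquad \sigma''=-\omega''/\omega^2+2\omega'^2/\omega^3 .
\end{equation}
The next two lemmas are pointwise statements.

\begin{lemma}\label{slow}
Let $\K$ be a compact set of good jets. There is $\eta>0$ such that $F\circ\varphi$ is good whenever $j\varphi\in\K$, $|\omega'|\le\eta$, $|\omega''|\le\eta$ and $\omega'\le\eta\omega$.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{slow}.} Put $s=1+\sigma$, which is comparable to $G$. By \eqref{omega}, $-\eta s\le\sigma'\le\eta s^2$ and $\sigma''\ge-\eta s^2$. Let $\kappa<1$ bound $\|\wedge^2B\|$ and $\theta$ on $\K$. Expanding $2\times2$ minors in a basis adapted to $\ker\ell$ gives
\begin{equation}\label{wedge}
\|\wedge^2(B+x\ell^2)\|\le\|\wedge^2B\|+|x|L\theta .
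\end{equation}
Thus $\beta_{B-\sigma\ell^2}/G\ge-\kappa|A|^2$ by \eqref{beta}, and $\Q_\sigma\ge cs|A|^2$. Expanding $\beta_{B-\sigma\ell^2}$ gives also $\Q_\sigma\ge\sigma^3a^2/G-Cs|A|^2$. A convex combination of the two bounds yields
$$
\Q_\sigma\ge c\,(s|A|^2+s^2a^2).
$$
If $|\sigma'|\le\sqrt\eta\,s$, then $\mathcal R\ge-C\sqrt\eta\,(s|A|^2+s^2a^2)$. Otherwise $\sigma'>0$ and $s>\eta^{-1/2}$, so $(\sigma^2L-\sigma-\sigma'L)/G\ge s/2$ for small $\eta$. Since $2a\tau\ge-sa^2/2-2\tau^2/s$, we then get $\mathcal R\ge-C\eta(s|A|^2+s^2a^2)$. In both cases $\tilde\Q>0$ if $\eta$ is small.

By \eqref{Bformula}, $\tilde\theta=\theta/G<1$. The metric $h+\sigma|\ell|^2$ dominates $h$, agrees with it on $\ker\ell$, and gives $\ell$ the squared norm $L/G$. Applying \eqref{wedge} in this metric, we find
$$
\|\wedge^2\tilde B\|\le\frac{\kappa}{G^2}\Big(1+\frac{\sigma L+|\sigma'|L^2}{G}\Big)\le\kappa(1+C\eta)<1 .
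$$
\qed

\begin{lemma}\label{fast}
Let $\K'$ be a compact set of Levi positive jets. There is $\Lambda\ge2$ such that $F\circ\varphi$ is good whenever $j\varphi\in\K'$, $\max(\omega,|\omega'|,|\omega''|)\le1/\Lambda$ and $\omega'\le-\Lambda\omega$.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{fast}.} As $\Lambda\to\infty$, the hypotheses give, uniformly,
$$
\sigma\to\infty,\qquad\sigma'/\sigma\to\infty,\qquad\sigma'/\sigma^2\to0,\qquad\sigma''\ge-o(\sigma\sigma').
$$
Assume that $\varphi$ vanishes at the point, and write $F\circ\varphi=F_1\circ\varphi_1$ with $\varphi_1=(e^{k\varphi}-1)/k$. Then $\sigma=\sigma_1+k$, $\sigma'=\sigma_1'+k\sigma_1$ and $\sigma''=\sigma_1''+3k\sigma_1'+k^2\sigma_1$. So for fixed $k$ the function $F_1$ has the same four properties. Taking $k$ large, we may therefore assume that $h>0$ on $\K'$. Now
$$
\Q_\sigma\ge(\sigma-C)|A|^2-C\sigma|v|^2,\qquad
\mathcal R\ge2\sigma'|v|^2-o(\sigma)|A|^2+\big(\tfrac12-o(1)\big)\sigma\sigma'a^2,
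$$
where we used $2a\tau\ge-\sigma a^2/2-2\tau^2/\sigma$. The sum is positive definite for large $\Lambda$. Finally $\|\tilde B\|\le\|B\|/G+(\sigma+\sigma'L)L/G^2\to0$. \qed

\subsection{Gluing good potentials}

\begin{proposition}\label{glue}
For each compact set $\K$ of good jets there are $\varepsilon_0,l>0$ with the following property. Let $T_0\in\R$ and $T_2>T_1=T_0+l$. Let $\K'$ be a compact set of Levi positive jets, $\K''$ a compact set of good jets, and $C_0>0$. Then there is a smooth function $F$, with $F'\ge1$, $F(x)=x$ for $x\le T_0$ and $F$ affine near $+\infty$, such that $F\circ\rho+\psi$ is good at every point where, in some chart, one of the following holds:
\begin{enumerate}
\item[(a)] $\rho\le T_1$, \ $j\rho\in\K$ and $|j\psi|\le\varepsilon_0$;
\item[(b)] $T_1\le\rho\le T_2$, \ $j\rho\in\K'$ and $|j\psi|\le C_0$;
\item[(c)] $\rho\ge T_2$, \ $j\rho\in\K''$ and $|j\psi|\le C_0$.
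\end{enumerate}
\end{proposition}

\noindent{\bf Proof of Proposition~\ref{glue}.} Apply Lemmas~\ref{slow} and~\ref{fast} to compact neighbourhoods of $\K,\K',\K''$. This gives constants $\eta,\Lambda,\eta''$, and we may take $\eta,\eta''\le1/8$. If $l$ is large in terms of $\eta$, there is a nonincreasing function $\omega_0$ with $|\omega_0'|,|\omega_0''|\le\eta/2$ that equals $1$ for $x\le T_0$ and $0$ for $x\ge T_1$. For small $\varepsilon$ put
$$
\omega=\omega_0+(1-\omega_0)\,\varepsilon e^{-\Lambda(x-T_0)}\qquad(x\le T_2).
$$
Continue $\omega$ on $[T_2,T_2+1]$ as a positive nonincreasing function of $C^2$ norm $O(\varepsilon)$ that is constant near $T_2+1$. Then let it rise to $1$ slowly enough for Lemma~\ref{slow} to apply with $\eta''$, and keep it equal to $1$ afterwards. Define $F$ by $F''/F'=1/\omega-1$ and $F(x)=x$ for $x\le T_0$. For small $\varepsilon$, the two lemmas prove the assertion when $\psi=0$, even for jets in the chosen neighbourhoods.

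Let $\omega_*(x)=\min_{y\le x}\omega(y)$. Where $\omega\le1/2$ we have $(\log F')'\ge1/(2\omega)\ge4|\omega'|/\omega$. As $F'$ is nondecreasing and at least $1$, it follows that $F'\ge\omega_*^{-4}/16$. By \eqref{omega} we also have $|F^{(k)}|\le C\omega^{1-k}F'$ for $k\le4$.

Now subtract a constant so that $\psi$ vanishes at the point $x_0$ considered, and write $F\circ\rho+\psi=F\circ\hat\rho$. Evaluate $\omega,\omega_*$ and $F'$ at $\rho(x_0)$. By the bounds on $F^{(k)}$, up to terms of order five at $x_0$,
$$
\hat\rho-\rho=\sum_{k\ge1,\ i+k\le4}c_{ik}\,\omega^{1-i-k}\,(\rho-\rho(x_0))^i\,(\psi/F')^k,
$$
with universally bounded $c_{ik}$. Hence $|j\hat\rho-j\rho|\le C\omega_*|j\psi|$ whenever $\omega_*|j\psi|\le1$, where $C$ depends only on a bound for $|j\rho|$. In case (a) this is small if $\varepsilon_0$ is small in terms of $\K$. In cases (b) and (c) it is small because $\omega_*\le\varepsilon$. So $j\hat\rho$ lies in the relevant neighbourhood, and $F\circ\hat\rho$ is good. \qed

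\medskip
\noindent{\bf Proof of Proposition~\ref{filling}.} Let $\K$ contain the jets of $\rho_{\mathbb B}$ on $\{\rho_{\mathbb B}\ge1\}$, in suitable charts. Put $T_0=1$ and $T_1=1+l$. Let $\rho_1$ be a smooth increasing convex function of $|z|^2$, finite on $\C^n$, that equals $\rho_{\mathbb B}$ on $\{\rho_{\mathbb B}\le T_1+1\}$.

Let $\rho$ be the elementary exhaustion. Choose a coordinate ball $\{|z|\le R\}$, centred at its minimum, on which $\rho$ has positive radial derivative off the centre. After dilating the coordinates we have $\max_{|z|\le1}\rho<\gamma<\min_{|z|=R}\rho$ for some $\gamma$. For $k$ large, let $\tilde\rho$ be a regularized maximum of $\rho_1$ and $k(\rho-\gamma)$ on the ball, and let $\tilde\rho=k(\rho-\gamma)$ outside it. Then $\tilde\rho$ is an elementary exhaustion, and it equals $\rho_{\mathbb B}$ near $\{\tilde\rho\le T_1\}$.

Choose $T_2>T_1$ so that $\tilde\rho$ is uniformly good on $\{\tilde\rho\ge T_2\}$, and apply Proposition~\ref{glue} with $\psi=0$. The exhaustion $F\circ\tilde\rho$ has $\Q>0$ everywhere and is uniformly good outside a compact set. So its metric has pinched negative sectional curvature. The metric is complete because this exhaustion has bounded gradient. \qed

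\section{Explicit potentials on nested domains}

We need a supply of good potentials with prescribed dilation weights. They are produced by iterating one operation, which preserves the following condition.

\begin{definition}
A strictly plurisubharmonic function, in any dimension, is {\it admissible} at a point if $\ell\ne0$, $\Q>0$, $\theta<1$ and, for all $A$ and $X$,
$$
{\rm(I)}\ \ \Q\ge\tau^2+2|v|^2-a^2,\qquad
{\rm(II)}\ \ |B(X,X)+\ell(X)^2|\le|X|^2-|\ell(X)|^2 .
$$
\end{definition}

Inequality (II) gives $L\le1$, hence $a^2\le|v|^2$, and it gives $\|B\|\le1$. Note that $|A|^2-2|v|^2+a^2$ is the squared norm of $A$ for the semipositive form $h-|\ell|^2$. So the Siegel potential is admissible.

{\it Admissible functions are good.} Indeed, if $\|\wedge^2B\|=1$, then $B(X,X)=-|X|^2$ on some real two-plane. By (II), $\ell$ is real on this plane, so it vanishes on a nonzero vector of it. This contradicts $\theta<1$.

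\begin{lemma}\label{step}
Let $\varphi$ be admissible and $0<\lambda<1$. Let $q(\zeta)$ be a nonnegative polynomial of degree two in new variables, with positive definite Levi form. Then $q-e^{-\lambda\varphi}$ is strictly plurisubharmonic with nonzero differential, and $-\log(e^{-\lambda\varphi}-q)$ is admissible wherever it is defined.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{step}.} The function $\lambda\varphi$ satisfies (II) by the triangle inequality. It satisfies (I) strictly for $A\ne0$, since $\Q>\lambda\Q\ge\lambda(\tau^2+2\lambda|v|^2-\lambda^2a^2)$. It also has $L<1$. So $r_0=-e^{-\lambda\varphi}$ is strictly plurisubharmonic, which proves the first assertion.

For the rest of the proof, norms refer to $h_r$. By \eqref{log}, conditions (I) and (II) for $-\log(-r)$ read
$$
N_r(A):=\Q_r+\frac{\beta_{B_r}}{E}+\frac{|A|^2}{R}\ge0,\qquad\|B_r\|\le\frac ER,
$$
and $\theta=(R/E)\,\|B_r|_{\ker\partial r}\|$.

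We may normalize so that $r_0=-1$ at the point and the Levi form of $q$ is the identity. Since $q\ge0$, we have $\|B_q\|\le1$ and $|\partial q|^2\le2q$. Put $E_0=1+L_{r_0}>1$, so that $\|B_{r_0}\|\le E_0$. For $r=r_0+q$ the metric is a product with a flat factor. We have $B_r=B_{r_0}\oplus B_q$, $R=1-q$ and $E=E_0+|\partial q|^2-q$. Therefore
$$
|E-E_0|\le q,\qquad E-RE_0=|\partial q|^2+q(E_0-1)\ge0,
$$
and the last inequality is strict if $q>0$. This proves (II), and it proves $\theta<1$ when $q>0$. If $q=0$, then $\partial q=0$, and the new $\theta$ is at most the larger of the old one and $1/E_0$.

Split $A$ into the block $A_0$ of the old variables, the block $A_2$ of the new ones, and the off-diagonal block $A_1$ with its adjoint. The form $N_r$ is the sum of three corresponding parts. By \eqref{beta}, the part of $A_0$ is at least
$$
N_{r_0}(A_0)+\Big(\frac qR-\frac{E_0|E-E_0|}{E}\Big)|A_0|^2\ge N_{r_0}(A_0).
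$$
The part of $A_2$ is at least $(1/R-1/E)|A_2|^2$. The part of $A_1$ is at least $2(1/R-E_0/E)|A_1|^2$. All three are nonnegative, which proves (I).

Suppose that the new form $\Q$ vanishes at $A$. Then $v=0$ and $N_r(A)=0$, so $A_0=0$ and $A_2=0$. If $q>0$, then also $A_1=0$. If $q=0$, the equation $v=0$ says that the columns of $A_1$ lie in $\ker\partial r_0$. On that space the norm of $B_{r_0}$ is strictly less than $E_0$, so again $A_1=0$. \qed

\medskip
Fix a splitting $\C^{n-1}=W_0\oplus\dots\oplus W_\nu$, with variables $\zeta_0,\dots,\zeta_\nu$, where $W_0$ may be zero. Fix a finite set $\mathcal A$ of positive rationals, elements $1>\alpha_1>\dots>\alpha_\nu$ of $\mathcal A$, and a positive integer $p$ such that $p/\alpha$ is an integer for all $\alpha\in\mathcal A$. By {\it nested data} we mean:
\begin{itemize}
\item a function $\delta_0=\re w-q_0(\zeta_0)$, where $q_0$ is a real quadratic form with positive definite Levi form;
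\item for $1\le k\le\nu$, a nonnegative polynomial $q_{\alpha_k}(\zeta_k)$ of degree two with positive definite Levi form;
\item for every other $\alpha\in\mathcal A$, a constant $q_\alpha\ge0$.
\end{itemize}
On the set where $\delta_0,\dots,\delta_\nu$ are positive, define
\begin{equation}\label{nested}
\delta_k^{\alpha_k}=\delta_{k-1}^{\alpha_k}-q_{\alpha_k},\qquad
S=\Big(\delta_0^p+\sum_{\alpha\in\mathcal A}q_\alpha^{p/\alpha}\Big)^{1/p},\qquad
\rho_{\rm in}=\log\frac{S}{\delta_\nu}.
\end{equation}

\begin{lemma}\label{core}
For all nested data, $-\log\delta_\nu$ is good. Moreover there is a compact set $\K$ of good jets with the following property. For every $\varepsilon>0$ there is $T_0>0$ such that, for all nested data and at every point where $\rho_{\rm in}\ge T_0$, there is a chart in which $j\rho_{\rm in}$ is interior to $\K$ and $|j\log S|<\varepsilon$.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{core}.} Put $\alpha_0=1$. The function $-\log\delta_0$ is the Siegel potential in suitable coordinates. By Lemma~\ref{step} with $\lambda=\alpha_k/\alpha_{k-1}$, each $-\alpha_k\log\delta_k$ is admissible in the variables $w,\zeta_0,\dots,\zeta_k$. This gives the first assertion.

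Consider any sequence of data and of points $x$. We omit the index and pass to subsequences freely.

\smallskip
{\bf Claim.} For each $k$ there are charts in the variables $w,\zeta_0,\dots,\zeta_k$, centred at $x$, in which the following holds in the $C^\infty$ topology near $0$. The functions $-\alpha_k\log(\delta_k/\delta_k(x))$ converge to an admissible function. The functions
\begin{equation}\label{aux}
\delta_0/\delta_0(x),\qquad q_{\alpha_i}/\delta_0(x)^{\alpha_i}\quad(1\le i\le k)
\end{equation}
converge, and their limits are constant if $\delta_k(x)/\delta_0(x)\to0$.
\smallskip

For $k=0$ this is the homogeneity of the Siegel domain. Assume it for $k-1$. Choose affine coordinates on $W_k$, centred at $x$, in which $\hat q=q_{\alpha_k}/\delta_{k-1}(x)^{\alpha_k}$ has the identity as Levi form. Since $\hat q\ge0$ and $\hat q(0)<1$, the polynomials $\hat q$ converge. If $\lim\hat q(0)<1$, then $\delta_k(x)$ is comparable to $\delta_{k-1}(x)$, and the product charts work by Lemma~\ref{step}.

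Otherwise put $r=\hat q-(\delta_{k-1}/\delta_{k-1}(x))^{\alpha_k}$, so that $R=-r(0)\to0$. By Lemma~\ref{step}, $r$ converges to a strictly plurisubharmonic function with nonzero differential. After a convergent sequence of holomorphic coordinate changes,
\begin{equation}\label{pinchuk}
-r=R+\re w-|z|^2+O(|w|^2+|w||z|+|z|^3).
\end{equation}
Replace $(z,w)$ by $(\sqrt R\,z,Rw)$. Then $-r/R\to1+\re w-|z|^2$, and the functions \eqref{aux} tend to constants. This proves the claim.

Take $k=\nu$. If $\rho_{\rm in}(x)\to\infty$, then $\delta_\nu(x)/\delta_0(x)\to0$ or $\delta_0(x)/S(x)\to0$. In both cases $S/S(x)\to1$ in the charts of the claim.

To conclude, use at each point Bochner's normal coordinates for the metric of $-\log\delta_\nu$. They are unique up to a unitary map, and their Taylor coefficients depend continuously on those of the metric. We have shown that in these charts the jets of $-\log\delta_\nu$ form a relatively compact subset of the good jets, and that $j\log S\to0$ uniformly as $\rho_{\rm in}\to\infty$. Let $\K$ be a compact neighbourhood of the closure of that subset. \qed

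\section{Good potentials on polynomial models}

\subsection{The space of models}

Fix $m\ge2$. Let $\PP$ be the set of convex polynomials $P\ge0$ on $\C^{n-1}$, of degree at most $m$, that vanish at $0$ but on no complex line through $0$. The set
$$
K_P=\{z:\ P(e^{it}z)\le1\text{ for all }t\in\R\}
$$
is a balanced convex body, and it depends continuously on $P$. Call $P$ {\it normalized} if $K_P$ lies between the closed balls of radii $1$ and $n$. The normalized polynomials form a compact subset of $\PP$. The John ellipsoid of a balanced body is Hermitian, so every $P$ can be normalized by a complex linear map. Hence $\X=\PP/GL_{n-1}(\C)$ is compact.

The {\it model} of $P$ is $D_P=\{\delta>0\}$, where $\delta=\re w-P(z)$, with base point $e=(0,1)$. For $x=(z,w)\in D_P$ put
$$
P_z(\zeta)=P(z+\zeta)-P(z)-dP(z)\zeta .
$$
The pair $(D_P,x)$ is affinely equivalent to $(D_{P_z/\delta},e)$, so it defines a point of $\X$. Unless we say otherwise, jets at a point of $\X$ are computed at the base point of a normalized model.

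If $P$ is normalized, then $P\le C|z|^m$ for $|z|\ge1$. So for $t\ge1$ the body $K_{P/t}$ contains the ball of radius $ct^{1/m}$. Therefore the map $(z,w)\mapsto(gz,w/t)$ that takes $(D_P,te)$ to a normalized model satisfies
\begin{equation}\label{contract}
\|g\|\le Ct^{-1/m}.
\end{equation}

Let $\XX$ be the space of pairs $(\Omega,x)$, where $\Omega\subset\C^n$ is a convex domain containing no complex line and $x\in\Omega$, with the local Hausdorff topology. The complex affine group acts properly and cocompactly on $\XX$ (Frankel \cite{Fr}), so the quotient is a compact Hausdorff space. The space $\X$ embeds in this quotient. Indeed, the $w$-axis is the largest complex subspace of the span of the recession cone of $D_P$. So an affine isomorphism between models preserves its direction, and has the form $(z,w)\mapsto(gz,w)$ if it fixes $e$.

A set $\Y\subset\X$ is {\it saturated} if, whenever it contains one point of a model, it contains all of them. A {\it potential} on such a set is a family of smooth functions $\Phi_P(z,\delta)$ on the models in $\Y$, each defined up to an additive constant. We require that the family be compatible with affine isomorphisms, and that all derivatives of positive order be jointly continuous in $(P,x)$. The aim of this section is the following result.

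\begin{proposition}\label{models}
There is a good potential on $\X$.
\end{proposition}

A function $u$ on $\Y$ induces a function on each model in $\Y$. Call $u$ {\it smooth} if these functions are smooth, with derivatives jointly continuous in $(P,x)$. If $\Y$ is closed, a smooth $u$ defines a potential $\Phi[u]$ by
\begin{equation}\label{integral}
d\Phi[u](x)=\int_0^\infty d(u/\delta)(x+te)\,dt .
\end{equation}
Indeed, by \eqref{contract}, at the base point of a normalized model the integrand and its derivatives are $O((1+t)^{-1-1/m})$. The same estimate gives $|j\Phi[u]|\le C\sup_\Y(|u|+|ju|)$. We have $-\delta\partial_\delta\Phi[u]=u$. Conversely, every potential $\Phi$ on $\Y$ equals $\Phi[-\delta\partial_\delta\Phi]$, because $d\Phi(x+te)\to0$ as $t\to\infty$, again by \eqref{contract}.

\begin{lemma}\label{extend}
Let $\Y\subset\X$ be closed and saturated, and suppose that it carries a good potential. Then there is an affinely invariant function $u(\Omega,x)$ on $\XX$, smooth in $x$ and with all $x$-derivatives continuous on $\XX$, such that on $\Y$ the potential $\Phi[u]$ is good and $u>0$.
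\end{lemma}

\noindent{\bf Proof of Lemma~\ref{extend}.} Let $\Phi[u_0]$ be the given potential. It is strictly convex in $\delta$, and its $\delta$-derivative tends to $0$ at infinity, so $u_0>0$. It suffices to approximate $u_0$ and $ju_0$ uniformly on $\Y$. By Tietze's theorem, $u_0$ extends to a continuous invariant function on $\XX$, which we now smooth.

Let $K_x$ be the largest balanced subset of $\Omega-x$, and let $|\cdot|_x$ be the Hermitian norm of its John ellipsoid, with volume element $dV_x$. Take a smooth $\chi\ge0$ with $\chi(0)>0$ that vanishes on $[1/16,\infty)$. Put
$$
\|X\|_x^2=\int_\Omega\chi(|x-y|_y^2)\,|X|_y^2\,dV_y(y).
$$
By convexity the integrand is supported in $x+\frac13\overline{K_x}$. So $\|\cdot\|_x$ is an invariant Hermitian norm whose $x$-derivatives exist and are continuous on $\XX$. Let $u(\Omega,x)$ be the average of $u_0(\Omega,y)$ for the measure $\chi(\|y-x\|_x^2/\eta^2)\,dy$. For small $\eta$ this function is defined, invariant and has the required regularity. On $\Y$ it is an average of $u_0(x+\eta g_xY)$ for a fixed measure in $Y$, where $g_x$ is the inverse square root of the matrix of $\|\cdot\|_x^2$. Hence it tends to $u_0$ on $\Y$, together with its jet, as $\eta\to0$. \qed

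\subsection{Multitype and normal form}

For $P\in\PP$ let $V_k$ be the set of vectors $X$ such that $\zeta\mapsto P(\zeta X)$ has degree at most $k$. Since $P$ is convex and nonnegative, these sets are complex subspaces, and $0=V_1\subset V_2\subset\dots\subset V_m=\C^{n-1}$. A basis adapted to this flag has degrees $m_1\le\dots\le m_{n-1}$, which form the {\it multitype} of $P$.

The flag is the same for all $P_z$. Each $m_i$ is lower semicontinuous in $P$, and the flag is continuous where the multitype is constant. Hence the sets
$$
\X_N=\Big\{\sum m_i\le N\Big\}\subset\X
$$
are closed and saturated. The multitype is locally constant on $\X_N\setminus\X_{N-1}$.

Fix a multitype, and let $\U\subset\X$ be the set on which it occurs. In adapted coordinates give $z_i$ and $\bar z_i$ the weight $1/m_i$, and let $\pi_t z=(t^{1/m_i}z_i)_i$. Group the coordinates into blocks $W_0,W_1,\dots,W_\nu$ of weights $\frac12>\frac{\alpha_1}2>\dots>\frac{\alpha_\nu}2$. Thus $W_0=V_2$, which may be zero. Let $\mathcal A=\{2\mu:\ 0<\mu<1,\ m!\,\mu\in\mathbb Z\}$.

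\begin{lemma}\label{normal}
To each $P$ of this multitype one can attach nonnegative polynomials $q^P_\alpha(z)$, $\alpha\in\mathcal A$, with the following properties.

{\rm(1)} The quotients $q^P_\alpha/\delta^\alpha$ are smooth functions on $\U$, and their sum is proper on $\U$.

{\rm(2)} Suppose that $M_j\to\infty$ and that all $M_jq^{P_j}_\alpha(0)$ are bounded. Then, along a subsequence and after complex linear changes of the variable $z$, the polynomials $\re w-P_j$ and $M_jq_\alpha^{P_j}$ converge to nested data $\delta_0$ and $q_\alpha$.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{normal}.} By convexity $P\le C(1+\sum|z_i|^{m_i})$, so all monomials of $P$ have weight at most $1$. The part of weight $1$ is $H=\lim_{t\to\infty}t^{-1}P\circ\pi_t$, which is convex and nonnegative. The vectors $X$ with $H(\C X)=0$ form a $\pi_t$-invariant complex subspace that meets each block trivially. So this subspace is zero, and $H\in\PP$.

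Let $E_\mu$ be the space of real weighted homogeneous polynomials of weight $1-\mu$. Give it the $L^2$ norm of the normalized Lebesgue measure on $K_H$. Let $\mathfrak n_\mu$ be the space of complex linear maps that send each block into the block whose weight is larger by $\mu$, or to zero if there is no such block.

The map $\mathfrak n_\mu\to E_\mu$, $Y\mapsto dH(z)Yz$, is injective. Indeed, if $Y$ is in its kernel, then the unipotent group $e^{tY}$ preserves the body $K_H$, so $Y=0$. Let $E'_\mu$ be the orthogonal complement of the image.

Composing $P$ with $e^Y$, where $Y\in\mathfrak n_\mu$, adds $dH(z)Yz$ to its part of weight $1-\mu$ and does not change the parts of larger weight. Every map that preserves the flag and is the identity on its quotients is uniquely a product of such exponentials, in increasing order of $\mu$. So there is a unique such map $g$ with
$$
P\circ g=H+\sum_\mu f_\mu,\qquad f_\mu\in E'_\mu .
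$$
Apply this to $P_z$, whose part of weight $1$ is again $H$. We obtain polynomial maps $z\mapsto f^P_\mu(z)$, with coefficients continuous in $P$. Put $q^P_{2\mu}=\|f^P_\mu\|^2$.

The normal form is unique up to block diagonal maps, and these respect the norms. So $q_\alpha^P$ does not depend on the adapted coordinates. Replacing $P$ by $\delta^{-1}P\circ\pi_\delta$ multiplies $f_\mu$ by $\delta^{-\mu}$. Hence $q_\alpha^P/\delta^\alpha$ is a smooth function on $\U$.

Let $P_j=H_j+\sum f_{\mu,j}$ be normal forms with $\|f_{\mu,j}\|$ bounded. Use block diagonal maps to normalize the restriction of $H_j$ to each block. By convexity the $H_j$ are then bounded, and a subsequence converges to a weighted homogeneous $H\in\PP$. Since $K_{H_j}\to K_H$, a subsequence of $P_j$ converges to a polynomial whose part of weight $1$ is $H$. This polynomial has the given multitype, which proves (1).

In the situation of (2) we obtain in this way $P_j\to H$. We first note that $f^P_\mu$ never depends on the variable in $W_0$. Indeed, for $X\in W_0$ and real $t$, the weights give $P(z+tX)=P(z)+t\,\partial_XP(z)+t^2\cdot{\rm const}$. This is convex in $z$ for all $t$, so $\partial_XP$ is affine and $P_{z+X}=P_z$.

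Now substitute $z=(\zeta_0,\zeta_1/\sqrt{M_j},\dots,\zeta_\nu/\sqrt{M_j})$. Then $P_j$ converges to the quadratic form $H|_{W_0}$, whose Levi form is positive definite. Along a subsequence,
$$
\sqrt{M_j}\,f_\mu^{P_j}(z)\longrightarrow c_\mu+df^H_\mu(0)(0,\zeta_1,\dots,\zeta_\nu).
$$
By homogeneity $f^H_\mu\circ\pi_t=t^\mu f^H_\mu$. So $df_\mu^H(0)$ vanishes on every block whose weight is not $\mu$.

It remains to show that, for $\mu=\alpha_k/2$, the kernel of $df^H_\mu(0)$ in $W_k$ contains no complex line. For $X\in W_k$ the polynomial $\partial_XH$ has weight greater than $1/2$, so it has no affine part. Thus $df^H_\mu(0)X$ is the orthogonal projection of $\partial_XH$ on $E'_\mu$. If this projection vanishes, then $H$ is constant along a vector field $X+Yz$. So $H$ vanishes on a curve through $0$ with tangent $X$. The set $\{H=0\}$ is convex and algebraic, hence it is a real linear subspace, and it contains $X$. As it contains no complex line, (2) follows. \qed

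\subsection{Proof of Proposition~\ref{models}}

We construct a good potential on $\X_N$ by induction on $N$. For $N=2(n-1)$ the polynomials are quadratic, and $-\log\delta$ is the Siegel potential in suitable coordinates.

Suppose that $\X_{N-1}$ carries a good potential. Lemma~\ref{extend} gives a potential $\Psi$ on all of $\X$ that is good and satisfies $-\delta\partial_\delta\Psi>0$ on a compact neighbourhood of $\X_{N-1}$. Put $\U=\X_N\setminus\X_{N-1}$. It has finitely many open and closed pieces, one for each multitype, and we choose all constants for these pieces simultaneously.

\medskip
{\it Step 1: the inner function.} Take $\K$ from Lemma~\ref{core}, then $\varepsilon_0$ and $l$ from Proposition~\ref{glue}, and then $T_0$ from Lemma~\ref{core} with $\varepsilon=\varepsilon_0$. Put $T_1=T_0+l$ and $T_2=T_1+1$.

For $M>0$, define $\delta_k$, $S$ and $\rho_{\rm in}$ on the models in $\U$ by \eqref{nested}, with $\delta_0=\delta$ and $q_\alpha=Mq_\alpha^P$. Then $\log S$ is a potential on all of $\U$, and $\rho_{\rm in}$ is a smooth function on an open subset of $\U$. If $M$ is large, the following hold:
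\begin{itemize}
\item $-\log\delta_\nu$ is good on $\{\rho_{\rm in}\le T_2\}$;
\item at each point of $\{T_0\le\rho_{\rm in}\le T_2\}$ there is a chart in which $j\rho_{\rm in}\in\K$ and $|j\log S|\le\varepsilon_0$.
\end{itemize}
Otherwise, take counterexamples with $M_j\to\infty$, at the base points of models $D_{P_j}$. There $\delta_\nu\le1\le S$, so $S\le e^{T_2}$ and $\delta_\nu\ge e^{-T_2}$. By Lemma~\ref{normal}(2), all the functions involved converge in $C^\infty$, near $e$, to those of some nested data. This contradicts Lemma~\ref{core}. Fix such an $M$.

\medskip
{\it Step 2: the outer function.} Write $S^p=\delta^p+d(z)^p$ with $d\ge0$. By Lemma~\ref{normal}(1), $d/\delta$ is a proper continuous function on $\U$. So a point of $\U$ approaches $\X_{N-1}$ exactly when $\delta/d\to0$. On $\{d>0\}$ define the smooth function
$$
\rho_{\rm out}(z,\delta)=\Psi(z,\delta)-\Psi(z,d(z)).
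$$
The set $\{\delta=d\}\subset\U$ is compact. So the functions $\log d(z)$ and $\Psi(z,d(z))$ have bounded derivatives of each positive order in normalized coordinates at $(z,d(z))$. By \eqref{contract}, for $\delta\le d$ these derivatives are $O((\delta/d)^{1/m})$ in normalized coordinates at $(z,\delta)$. Consequently
\begin{equation}\label{decay}
\text{all derivatives of }\rho_{\rm out}-\Psi\text{ and of }\log S\text{ tend to }0\text{ as }\delta/d\to0 .
\end{equation}
In particular $|j\log S|\le C_0$ on $\U$ for some $C_0$. Also, there is $c_0>0$ such that, on $\{\delta\le c_0d\}$, the jets of $\rho_{\rm out}$ lie in a compact set $\K''$ of good jets and $c\le-\delta\partial_\delta\rho_{\rm out}\le C$.

\medskip
{\it Step 3: joining the level sets.} If $d(z)=0$, then $\rho_{\rm in}(z,\cdot)=0$. Suppose that $d(z)>0$. As functions of $\delta$, the quotient $\delta_\nu/\delta$ is nondecreasing and $S/\delta$ has negative derivative. So $\rho_{\rm in}(z,\cdot)$ decreases from $+\infty$ to $0$ with negative derivative. For $y>0$ the level set $\{\rho_{\rm in}=y\}$ is therefore a graph $\delta=\delta_{\rm in}(y,z)$ over $\{d>0\}$, and $\delta_{\rm in}\ge e^{-y}d$.

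In the same way, for large $y$ the part of $\{\rho_{\rm out}=y\}$ in $\{\delta\le c_0d\}$ is a graph $\delta=\delta_{\rm out}(y,z)$. The quotient $\delta_{\rm out}/d$ is bounded below for each $y$, and it tends uniformly to $0$ as $y\to\infty$. Choose $T$ so large that $\delta_{\rm out}(y+T,\cdot)<\delta_{\rm in}(y,\cdot)$ for $T_1\le y\le T_2$.

Let $\chi$ be smooth and nondecreasing, equal to $0$ for $y\le T_1$ and to $1$ for $y\ge T_2$. The right side of the equation
$$
\delta=(1-\chi(y))\,\delta_{\rm in}(y,z)+\chi(y)\,\delta_{\rm out}(y+T,z)
$$
has negative $y$-derivative. Solving for $y$, and extending by $0$ on $\{d=0\}$, defines a smooth proper function $\rho$ on $\U$. It equals $\rho_{\rm in}$ on $\{\rho\le T_1\}$ and $\rho_{\rm out}-T$ on $\{\rho\ge T_2\}$.

A domain $\{\re w>f(z)\}$ is strongly pseudoconvex exactly when $f$ is strictly plurisubharmonic. Good jets are Levi positive. So for $T_1\le y\le T_2$ the functions $P+\delta_{\rm in}(y,\cdot)$ and $P+\delta_{\rm out}(y+T,\cdot)$ are strictly plurisubharmonic, and so are their convex combinations. Hence the jets of $\rho$ on the compact set $\{T_1\le\rho\le T_2\}$ lie in a compact set $\K'$ of Levi positive jets.

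\medskip
{\it Step 4: gluing.} Take $F$ from Proposition~\ref{glue}, and define on $\U$
$$
\Phi=F\circ\rho-\log S .
$$
On $\{\rho\le T_0\}$ this is $-\log\delta_\nu$, which is good. Elsewhere it is good by (a), (b) and (c). Let $k$ be the slope of $F$ near $+\infty$, and put $\Phi=k\Psi$ on $\X_{N-1}$. By \eqref{decay}, all derivatives of $\Phi$ are continuous on $\X_N$. So $\Phi$ is a good potential on $\X_N$. The induction ends with $\X_{m(n-1)}=\X$. \qed

\section{From the models to the domain}\label{transfer}

\noindent{\bf Proof of Proposition~\ref{boundary}.} Let $1-\delta_D$ be the Minkowski functional of $D$. Thus $\delta_D$ is concave, and it is smooth off the origin. For $\xi\in\partial D$ let $H_\xi$ be the complex tangent space, and for $0<\varepsilon\le1/2$ put
$$
K(\xi,\varepsilon)=\{X\in H_\xi:\ -\delta_D(\xi+e^{it}X)\le\varepsilon\text{ for all }t\in\R\}.
$$
Every complex tangent line has finite order of contact with $\partial D$. By compactness these orders are bounded by some $m$, and $K(\xi,\varepsilon)$ lies in the ball of radius $C\varepsilon^{1/m}$. We use the space $\X$ associated with this $m$.

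Let $J_{\xi,\varepsilon}:\C^{n-1}\to H_\xi$ be a complex linear map taking the unit ball onto the John ellipsoid of $K(\xi,\varepsilon)$. Let $n_\xi\in\C\xi$ satisfy $d\delta_D(\xi)(wn_\xi)=\re w$. Then $-\xi=\gamma_\xi n_\xi$, where $\gamma_\xi$ is bounded and $\re\gamma_\xi=1$. At the point $(1-\varepsilon)\xi$ we use the affine chart
$$
T_{\xi,\varepsilon}(z,w)=(1-\varepsilon)\xi+J_{\xi,\varepsilon}z+\varepsilon(w-1)n_\xi .
$$

The function $-\delta_D(\xi+J_{\xi,\varepsilon}z)/\varepsilon$ lies between $0$ and $1$ on the unit ball. Its derivatives of order greater than $m$ are $O(\varepsilon^{1/m})$. So its Taylor polynomial of degree $m$ has bounded coefficients. This has two consequences.

First, every sequence $(\xi,\varepsilon)$ with $\varepsilon\to0$ has a subsequence along which $\xi$ converges and
\begin{equation}\label{scaling}
\varepsilon^{-1}\delta_D\circ T_{\xi,\varepsilon}\longrightarrow\re w-P(z)\qquad\text{in }C^\infty_{\rm loc},
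\end{equation}
with $P\in\PP$ normalized. Here we use that derivatives of order at least two involving $w$ tend to $0$. In particular $(T_{\xi,\varepsilon}^{-1}D,e)\to(D_P,e)$ in $\XX$.

Second, $-\delta_D(\xi+J_{\xi,\varepsilon}z)\le C\varepsilon|z|^m$ when $|z|\ge1$ and $|J_{\xi,\varepsilon}z|\le1$. Therefore
\begin{equation}\label{contract2}
\|d(T_{\xi,\varepsilon'}^{-1}\circ T_{\xi,\varepsilon})\|\le C(\varepsilon/\varepsilon')^{1/m}\qquad(\varepsilon\le\varepsilon'\le1/2).
\end{equation}

Apply Lemma~\ref{extend} to $\Y=\X$, using Proposition~\ref{models}, and let $u$ be the resulting function. Choose $f\in C^\infty(D)$ equal to $u(D,\cdot)/\delta_D$ near $\partial D$, and define
$$
\Phi(x)=\int_0^1f((1-s)x)\,ds .
$$
Along a sequence as in \eqref{scaling}, $\varepsilon f\circ T_{\xi,\varepsilon}\to u/\delta$ in $C^\infty_{\rm loc}(D_P)$. Hence each derivative of $\varepsilon f\circ T_{\xi,\varepsilon}$ at $e$ is bounded uniformly in $\xi$ and $\varepsilon\le1/2$.

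Substitute $s=\varepsilon t$. By \eqref{contract2}, each derivative of positive order of $\varepsilon f((1-\varepsilon t)T_{\xi,\varepsilon})$ at $e$ is $O((1+t)^{-1-1/m})$. In the range $(1-s)(1-\varepsilon)\le1/2$, this bound follows directly from $\|dT_{\xi,\varepsilon}\|\le C\varepsilon^{1/m}$. In the chart $T_{\xi,\varepsilon}$, the homothety of ratio $1-\varepsilon t$ converges to $(z,w)\mapsto(z,w+t\gamma)$, where $\re\gamma=1$. The function $u/\delta$ does not depend on $\operatorname{Im}w$. So dominated convergence and \eqref{integral} give
$$
j(\Phi\circ T_{\xi,\varepsilon})(e)\longrightarrow j\Phi[u]_P(e).
$$
These limits lie in a compact set of good jets. Hence $\Phi$ is uniformly good near $\partial D$.

Also $\varepsilon\,d\Phi((1-\varepsilon)\xi)\xi\to u(D_P,e)$, which is bounded below by a positive constant. So the radial derivative of $\Phi$ is at least $c/\delta_D$ near $\partial D$, and $\Phi$ tends to $+\infty$. This proves Proposition~\ref{boundary} and completes the proof of Theorem~\ref{main}. \qed

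\section{Negative curvature on Stein manifolds}

\noindent{\bf Proof of Theorem~\ref{second}.} Clearly (ii) implies (iii). Under (iii), the squared distance from a point is smooth, proper and has positive definite Hessian, by the Cartan--Hadamard theorem and Hessian comparison. Since the metric is K\"ahler, it is an elementary exhaustion. This gives (i).

Assume (i). By Morse theory $X$ is contractible. Take $T_0=1$, $T_1$ and the elementary exhaustion $\tilde\rho$ from the proof of Proposition~\ref{filling}, whose construction did not use goodness at infinity. Take $\omega_0$ from the proof of Proposition~\ref{glue}. Let $\Lambda_0\le\Lambda_1\le\cdots$ be constants given by Lemma~\ref{fast}, with $\Lambda_k$ valid for the jets of $\tilde\rho$ on the compact set $\{T_1\le\tilde\rho\le T_1+k+1\}$.

Choose a smooth nonincreasing $\chi$ that is positive on $(-\infty,1)$ and zero on $[1,\infty)$. Put
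$$
\vartheta_k(x)=\epsilon_k\,e^{-\Lambda_kx}\chi(x-T_1-k),\qquad
\omega=\omega_0+(1-\omega_0)\sum_{k\ge0}\vartheta_k .
$$
Here $\epsilon_k>0$ is chosen so that the $C^k$ and $C^2$ norms of $\vartheta_k$ on $[1,\infty)$ are at most $2^{-k-1}\epsilon/\Lambda_k$. For small $\epsilon$, Lemma~\ref{slow} applies on $[T_0,T_1]$. On $[T_1+k,T_1+k+1)$ only the terms of index at least $k$ are nonzero. Hence $\omega'\le-\Lambda_k\omega$ there, and Lemma~\ref{fast} applies.

Define $F$ by $F''/F'=1/\omega-1$ and $F(x)=x$ for $x\le1$. Then $F\circ\tilde\rho$ has $\Q>0$ on all of $X$. Where $\tilde\rho\ge T_1$, its metric dominates $F''|\partial\tilde\rho|^2\ge|\partial\tilde\rho|^2$. So the exhaustion $\tilde\rho$ is Lipschitz and the metric is complete. This proves (ii).

Finally, let $\rho$ be an elementary exhaustion and suppose that $\{\rho<c\}$ is nonempty. Then $-\log(c-\rho)$ is an elementary exhaustion of this set. Along any sequence tending to the boundary, the rescaling \eqref{pinchuk} makes a subsequence of its jets converge to the jet of the Siegel potential. So it is uniformly good outside a compact set, and Proposition~\ref{filling} applies. \qed

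\end{document}
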